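# The Siegel Formula for Absolutely Admissible Representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a simply connected, absolutely almost simple group over a number field, and let $X$ be an absolutely admissible representation in the sense of Igusa. We determine exactly when Igusa's conjectural Siegel formula holds for $(G,X)$. The Eisenstein–Siegel series fails to converge absolutely for two families of representations of $\mathrm{Sp}_{2n}$ and for three sporadic pairs, and one further pair requires a correction term. In all other cases we prove the formula, for every rational form. We also prove a summed version valid in every case.

## Introduction

### 0.1. Motivation

In 1965, Weil [We] recast Siegel's theorem on quadratic forms as an equality between the integral of a theta series and an Eisenstein series. Both sides can be written down far outside the classical setting. For which representations are they equal?

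Let $k$ be a number field with adele ring $\mathbb A$, and fix a non-trivial character $\psi$ of $\mathbb A/k$. Let $G$ be a simply connected, absolutely almost simple $k$-group, and let $X$ be a $k$-representation with $X^G=0$. Igusa [I2, I4] calls $X$ *absolutely admissible* if, over every finite extension of $k$, every theta series $\sum_{\xi\in X(k)}\Phi(g\xi)$ is integrable on $G(\mathbb A)/G(k)$. He introduced this class as the natural domain of validity of the Siegel formula (see also [H2, H3]).

For such $X$, the ring of invariants is freely generated by homogeneous polynomials $f_1,\dots,f_N$. Fix any such generators over $k$, and write $f=(f_1,\dots,f_N)$ and $f_b=\sum b_jf_j$. Each fiber $Y_i=f^{-1}(i)$ contains a dense orbit $U_i$, and the union $X'$ of these orbits is called the principal subset. For a Schwartz–Bruhat function $\Phi$ on $X(\mathbb A)$, set
$$I(\Phi)=\int_{G(\mathbb A)/G(k)}\sum_{\xi\in X'(k)}\Phi(g\xi)\,dg,\qquad F^*_\Phi(b)=\int_{X(\mathbb A)}\Phi(x)\psi(f_b(x))\,dx,$$
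using Tamagawa measures. The conjectural Siegel formula is the assertion that, for all $\Phi$,
$$I(\Phi)=\sum_{b\in k^N}F^*_\Phi(b),\quad\text{the series being absolutely convergent.}\tag{SF}$$
The right-hand side is the *Eisenstein–Siegel series*.

Weil treated the classical systems of quadratic invariants. Mars [Ma] treated the cubic invariant of $E_6$. Igusa treated the Pfaffian [I3], developed a general Poisson formula for a single polynomial [I5], and studied the exponential sums of the Freudenthal quartic [I6]. Haris [H1] expressed $I(\Phi)$ through integrals over the fibers. As far as we know, (SF) has remained open when there are several invariants, not all quadratic, and no failure of convergence has been observed.

### 0.2. What Do We Prove?

In Part 1, we evaluate $I(\Phi)$ for every absolutely admissible pair by applying a summation method to the Eisenstein–Siegel series. In Part 2, we show that the series converges absolutely outside an explicit list. In Part 3, we show that it does not converge absolutely for the pairs on that list. We now state these results.

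### 0.3. A Summed Siegel Formula

One pair needs special notation. For $(\mathrm{Sp}_6,\Lambda^3_0V)$, the stabilizer of $x\in U_0(k_v)$ has a form of $\mathrm{PGL}_2$ as its reductive quotient [I1]. Let $\kappa_v(x)=\pm1$ be the invariant of the corresponding quaternion algebra, and set
$$K(\Phi)=\int_{U_0(\mathbb A)}\Phi(x)\prod_v\kappa_v(x_v)\,|dx/df|.$$
This distribution is non-zero. For all other pairs, set $K=0$.

**Theorem A.** *Fix a Euclidean norm on $(k\otimes\mathbb R)^N$. For every absolutely admissible pair and every $\Phi$,*
$$I(\Phi)=K(\Phi)+\lim_{n\to\infty}\ \sum_{b\in (n!)^{-1}\mathcal O_k^N}e^{-\|b\|^2/n}F^*_\Phi(b).$$

The main observation is that absolute admissibility forces the fibers of $f$ to have terminal singularities. Indeed, a crepant divisor on a resolution of a fiber would contribute the divergent Euler product $\zeta_k(1)$ to the theta integral.

### 0.4. Convergence and Divergence

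We say that $(G,X)$ is of *divergent type* if over $\bar k$ it is one of the following:

1. $(\mathrm{Sp}_{2n},\Lambda^2_0V)$ or $(\mathrm{Sp}_{2n},\Lambda^2_0V\oplus V)$, with $n\ge3$;
2. $(\mathrm{Spin}_8,\ \mathbf 8\oplus\mathbf 8'\oplus\mathbf 8'')$;
3. $(\mathrm{Spin}_9,\ \mathbf{16}\oplus\mathbf 9\oplus\mathbf 9)$;
4. $(F_4,\ \mathbf{26}\oplus\mathbf{26})$.

**Theorem B.** *If $(G,X)$ is not of divergent type, then the Eisenstein–Siegel series converges absolutely for every $\Phi$, and*
$$I(\Phi)=K(\Phi)+\sum_{b\in k^N}F^*_\Phi(b).$$

**Theorem C.** *If $(G,X)$ is of divergent type, then $\sum_{b\in k^N}|F^*_\Phi(b)|=\infty$ whenever $\int\Phi\ne0$.*

Thus (SF) holds if and only if $(G,X)$ is neither of divergent type nor $(\mathrm{Sp}_6,\Lambda_0^3V)$. The answer does not depend on $k$, on the rational form, or on the homogeneous generators.

# Part 1. A Summed Siegel Formula

## 1. Notation and Conventions

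Set $d=\dim X-N$, and let $\theta_i=dx/df$ be the invariant gauge form on $U_i$. Local additive measures are self-dual. At a finite place $v$, we write $\varpi$ for a uniformizer and $\mathbb F_q$ for the residue field. At almost all $v$, we write $F_v^*$ for the local integral attached to $\mathbf 1_{X(\mathcal O_v)}$, and define
$$S_v(b)=F_v^*(b/\varpi),\qquad a_v=\sum_{b\neq0}|S_v(b)|,\qquad \nu_v(i)=q^{-d}\,\#Y_i(\mathbb F_q)\qquad(b,i\in\mathbb F_q^N).$$
We also write $\psi$ for the character $t\mapsto\psi_v(t/\varpi)$ of $\mathbb F_q$.

For a function $\varphi$ on $\mathbb F_q^n$, let $\|\varphi\|_*$ be the sum of the absolute values of its non-constant Fourier coefficients. Then $a_v=\|\nu_v\|_*$. This seminorm does not increase under restriction to an affine subspace. By Parseval's identity for the uniform probability measure,
$$\|\varphi\|_*\le q^{n/2}\|\varphi\|_2.\tag{1.1}$$

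We write $V$ for the standard representation of a classical group, and $Q$ for an invariant quadratic form. Let $J_a$ be the Jordan algebra of Hermitian $3\times3$ matrices over the split composition algebra of dimension $a$. It has a trace form $T$, a cubic norm $\det$, and a quadratic adjoint $x^\#$ with polarization $x\times y$. Thus $\mathbf{27}=J_8$, and $\mathbf{26}$ is its traceless part.

For $\mathrm{Spin}_9$ and $\mathrm{Spin}_{10}$, the square $s^2\in V$ of a spinor $s\in\mathbf{16}$ is defined by $(x,s^2)=\langle x\cdot s,s\rangle$. The cone $s^2=0$ has dimension $11$.

## 2. A Review of Absolutely Admissible Representations

### 2.1. Classification

By Igusa's criterion [I2], $X$ is absolutely admissible if and only if
$$\sum_{\mu}\max(0,\langle\mu,\lambda\rangle)<\langle2\rho,\lambda\rangle$$
for every non-zero dominant coweight $\lambda$ of $G_{\bar k}$. Here $\mu$ runs over the weights of $X$ with multiplicity. By convexity, it suffices to test the fundamental coweights. This gives the following list over $\bar k$, up to automorphisms of $G$. For the invariants, see [I4, Sc].

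| Row | $G$ | $X$ | Generators |
|---|---|---|---|
| 1 | $\mathrm{SL}_n$ | $rV+r'V^*$, $r+r'<n$ | contractions |
| 2 | $\mathrm{Sp}_{2n}$ | $rV$, $r\le n$ | Gram matrix |
| 3 | $\mathrm{Spin}_m$, $m\ge7$ | $rV$, $2r+2<m$ | Gram matrix |
| 4 | $G_2$; $\mathrm{Spin}_7$; $\mathrm{Spin}_9$ | $r\cdot\mathbf 7$; $r\cdot\mathbf 8$ (both with $r\le2$); $\mathbf{16}$ | Gram matrix |
| 5 | $\mathrm{SL}_n$, $n\ge4$ | $\Lambda^2V$, $\Lambda^2V+V$, $\Lambda^2V+V^*$ | none, or a Pfaffian |
| 6 | $\mathrm{Sp}_{2n}$, $n\ge2$ | $\Lambda^2_0V$, $\Lambda^2_0V+V$ | coefficients $e_2,\dots,e_n$ of the Pfaffian characteristic polynomial |
| 7 | $\mathrm{Spin}_7$; $\mathrm{Spin}_8$ | $\mathbf 7+\mathbf 8$; $\mathbf 8+\mathbf 8'$ | two quadratic forms |
| 8 | $\mathrm{Spin}_8$ | $\mathbf 8+\mathbf 8'+\mathbf 8''$ | $Q(x),Q(y),Q(z),\mathrm{tr}(xyz)$ |
| 9 | $\mathrm{Spin}_9$ | $\mathbf{16}+rV$, $r=1,2$ | $(x_j,x_l),(x_j,s^2),Q(s)$ |
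| 10 | $\mathrm{Spin}_{10}$ | $\mathbf{16}+rV$, $r\le2$ | $(x_j,x_l),(x_j,s^2)$ |
| 11 | $\mathrm{Sp}_6$; $\mathrm{Spin}_{11}$, $\mathrm{Spin}_{12}$; $E_7$ | $\Lambda^3_0V$; $\mathbf{32}$; $\mathbf{56}$ | Freudenthal quartic $\Delta$ of $J_1$; $J_4$; $J_8$ |
| 12 | $\mathrm{Spin}_{12}$ | $\mathbf{32}+V$ | $\Delta(s),Q(x)$ |
| 13 | $F_4$ | $\mathbf{26}$ | $T(x,x),\det x$ |
| 14 | $F_4$ | $2\cdot\mathbf{26}$ | Gram matrix, coefficients of $\det(\alpha x+\beta y)$, $T(x^\#,y^\#)$ |
| 15 | $E_6$ | $\mathbf{27}$; $2\cdot\mathbf{27}$ | $\det x$; coefficients of $\det(\alpha x+\beta y)$ |
| 16 | $E_6$ | $\mathbf{27}+\mathbf{27}^*$ | $T(x,y),\det x,\det y,T(x^\#,y^\#)$ |

### 2.2. The Fibers

The geometry of the principal subset is the subject of [I4]. We prove the version we need in Appendix B.

**Proposition 2.1.** *Over $\bar k$, the following hold.*

1. *The map $f$ is flat, with normal irreducible fibers.*
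2. *Each $Y_i$ has a dense orbit $U_i$, whose complement has codimension at least two. The map $f$ is smooth along $U_i$.*
3. *The stabilizer of a point of $U_i$ is connected, with semisimple reductive quotient. This quotient is simply connected, except that it is $\mathrm{PGL}_2$ for $(\mathrm{Sp}_6,\Lambda^3_0V)$ and $i=0$.*

**Lemma 2.2.** *For almost all $v$, uniformly in $i\in\mathbb F_q^N$, both $\nu_v(i)$ and $q^{-d}\#U_i(\mathbb F_q)$ are $1+O(q^{-2})$.*

*Proof.* The assertions of Proposition 2.1 spread out to almost all $v$. The complement of $U_i$ has $O(q^{d-2})$ points. By Lang's theorem, $\#U_i(\mathbb F_q)=\#G(\mathbb F_q)/\#H(\mathbb F_q)$ for a stabilizer $H$. A connected group $H$ with semisimple reductive quotient has $q^{\dim H}(1+O(q^{-2}))$ points. ∎

## 3. Proof of Theorem A

### 3.1. Step 1: Unfolding

Write $I=\sum_{i\in k^N}I_i$, where $I_i$ is the contribution of $U_i(k)$. The following computation is essentially that of [We, H1]. The term $K$ arises by Fourier inversion on the set of adelic orbits, as in [LL].

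**Proposition 3.1.** *We have $I_i(\Phi)=\int_{U_i(\mathbb A)}\Phi\,|\theta_i|$, except that $K(\Phi)$ must be added when $i=0$. These integrals converge absolutely.*

*Proof.* We may assume $\Phi\ge0$. Suppose first that the stabilizers have simply connected reductive quotient. The Hasse principle holds for homogeneous spaces of $G$ whose geometric stabilizers are connected and have no non-trivial characters [Bo, §7]. So we may assume that $U_i$ has a rational point, with stabilizer $H$.

For both $G$ and $H$, the set $H^1(k_v,\cdot)$ is trivial at finite places, and $H^1(k,\cdot)=\prod_{v\mid\infty}H^1(k_v,\cdot)$ [PR, Theorems 6.4, 6.6]. Hence
$$G(k)\backslash U_i(k)\longrightarrow G(\mathbb A)\backslash U_i(\mathbb A)$$
is bijective. The orbit of $\xi\in U_i(k)$ contributes $\tau(G_\xi)\int_{G(\mathbb A)\xi}\Phi\,|\theta_i|$, and the Tamagawa number $\tau(G_\xi)$ is $1$ [Ko]. This proves the formula. Finiteness follows from admissibility.

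In the remaining case $G$ is split, because $\Lambda^3_0V$ is defined over $k$. The rational and local orbits in $U_0$ therefore correspond to quaternion algebras. By class field theory, the rational orbits correspond bijectively to the adelic orbits on which $\kappa=\prod\kappa_v$ equals $1$. Each stabilizer has Tamagawa number $2$, so
$$I_0(\Phi)=\int_{U_0(\mathbb A)}(1+\kappa)\Phi\,|\theta_0|.$$
To obtain absolute convergence, majorize $\Phi$ by a function whose factor at one finite place gives equal mass to the two local orbits. ∎

Since $\kappa_v=1$ on $U_0(\mathcal O_v)$ for almost all $v$, the Euler product for $K$ converges absolutely. In particular $K\ne0$ in the $\mathrm{Sp}_6$ case.

### 3.2. Step 2: Resolving the Fibers

**Proposition 3.2.** *Every geometric fiber of $f$ has terminal singularities.*

*Proof.* It suffices to treat $i\in\bar k^N$. Since $Y_i$ is a normal complete intersection, $\theta_i$ generates its canonical sheaf. Choose a log resolution which is an isomorphism over $U_i$. Suppose that $\theta_i$ has order $a\le0$ along an exceptional prime divisor $D$.

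After enlarging $k$, we may assume that all these data are defined over $k$, that $D$ is geometrically irreducible, and that $U_i(k)\neq\emptyset$. For almost all $v$, there are $q^{d-1}(1+O(q^{-1/2}))$ points of $D(\mathbb F_q)$ on no other boundary component. The residue disc of each has $|\theta_i|$-measure
$$q^{1-d}\int_{\varpi\mathcal O_v}|t|^a\,dt\ge q^{-d}.$$
Together with Lemma 2.2, this gives
$$\int_{U_i(k_v)\cap X(\mathcal O_v)}|\theta_i|\ge1+q^{-1}+O(q^{-3/2}).$$
The product over $v$ diverges. This contradicts Proposition 3.1 over the enlarged field. ∎

### 3.3. Step 3: Continuity of the Adelic Density

We use the following results.

**Theorem 3.3.** *Let $f$ be a flat polynomial map between affine spaces over $\mathbb Q$, with fibers of dimension $d$.*

1. ([AA, Theorem 3.4] for $\mathbb Q_p$; [Re] for $\mathbb R$.) *If the fibers have rational singularities, then the pushforward of a smooth compactly supported measure has a continuous density.*
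2. ([CGH, §§2.1.1, 4], the case of $2$-smooth morphisms.) *If the fibers are terminal, then for all large $p$, all $m\geq1$ and all $i\in\mathbb Z_p^N$,*
$$p^{-md}\#Y_i(\mathbb Z/p^m)=p^{-d}\#Y_i(\mathbb F_p)+O(p^{-2}),$$
*with an implied constant depending only on $f$.*

**Proposition 3.4.** *The measure $f_*(\Phi\,dx)$ on $\mathbb A^N$ has a continuous density $F_\Phi$. It is compactly supported in the finite variables, and uniformly rapidly decreasing in the archimedean ones. For $i\in k^N$,*
$$F_\Phi(i)=\int_{U_i(\mathbb A)}\Phi\,|\theta_i|.$$

*Proof.* Restriction of scalars replaces the fibers by products of fibers, so it preserves Lemma 2.2 and Proposition 3.2. We may therefore take $k=\mathbb Q$ and $\Phi=\bigotimes\Phi_v$. Terminal singularities are rational, so Theorem 3.3(1) gives a continuous local density $F_v$ when $\Phi_v$ has compact support.

We first identify $F_v(i)$ for rational $i$, assuming as we may that $N\geq1$. The functional $\Phi_v\mapsto F_v(i)$ is a positive measure on $Y_i(\mathbb Q_v)$, which agrees with $|\theta_i|$ on $U_i(\mathbb Q_v)$. By continuity, it is a constant multiple of
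$$\lim_{s\to0^+}s\int\Phi_v\,|f-i|^{s-N}dx.$$
Choose a polynomial $h$ vanishing on $Y_i\setminus U_i$ but not on $Y_i$. Take a log resolution in $X$ of $h$ and the ideal of $Y_i$. As $Y_i$ has canonical singularities, every divisor $D$ other than the one obtained by blowing up $Y_i$ has log discrepancy greater than $N\operatorname{ord}_D(Y_i)$ [Mu, Theorem 2.1]. Along that one divisor, $h$ has order zero. Thus, for small $\delta>0$, the expression under the limit stays bounded after inserting $|h|^{-\delta}$. It follows that $Y_i\setminus U_i$ carries no mass, and $F_v(i)=\int\Phi_v|\theta_i|$.

Now let $\Phi_\infty$ be a Schwartz function. For functions supported in a fixed ball, positivity gives $\sup|F_\infty|\ll\sup|\Phi_\infty|$. By a dyadic decomposition and the homogeneity of $f$, the density of a Schwartz function is bounded and continuous, and is given at rational points by the same integral. Multiplying $\Phi_\infty$ by polynomials in $f$ shows that it decreases rapidly.

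Finally, for almost all $p$, the function $F_p$ is supported on $\mathbb Z_p^N$. There it equals $1+O(p^{-2})$, by Theorem 3.3(2) and Lemma 2.2. So $\prod_vF_v$ converges uniformly, and the proposition follows. ∎

### 3.4. Step 4: Poisson Summation

By Proposition 3.4, $P(u)=\sum_{i\in k^N}F_\Phi(u+i)$ is continuous on the compact group $(\mathbb A/k)^N$. Its Fourier series is $\sum_bF^*_\Phi(b)\psi(-b\cdot u)$. By Proposition 3.1, $P(0)=I(\Phi)-K(\Phi)$.

The weight in Theorem A is the restriction to $k^N$ of a Schwartz–Bruhat function, namely a Gaussian times the indicator function of $(n!)^{-1}\widehat{\mathcal O}_k^N$. Its Fourier transform $w_n$ is a probability density, and these densities concentrate at $0$ as $n\to\infty$. The weighted sum equals $\int_{\mathbb A^N}P\,w_n$, which tends to $P(0)$. This proves Theorem A. ∎

# Part 2. Convergence of the Eisenstein–Siegel Series

## 4. A Convergence Criterion

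Let $\ell(f)$ be the log canonical threshold of the ideal generated by the components of $df_b(x)$, on the variety of pairs $(x,b)$ with $b\ne0$. This is a geometric invariant, so it is the same for all rational forms.

**Proposition 4.1.** *If $\ell(f)>2N+1$ and $\sum_va_v<\infty$, then $\sum_{b\in k^N}|F^*_\Phi(b)|<\infty$ for every $\Phi$.*

For the proof, fix $s$ with $2N+1<s<\ell(f)$.

### 4.1. Step 1: Integrability at Each Place

We claim that $F^*_{\Phi_v}\in L^1(k_v^N)$ for every $v$. Let $e=2$ if $v$ is complex and $e=1$ otherwise, and use the ordinary modulus at complex places.

Suppose first that $\Phi_v$ is supported in a fixed ball. Let $|b|\asymp R\ge1$. Choose $t\in k_v$ with $|t|\asymp R^{-1/2}$, and a test function $\chi$ of integral one. Then
$$F^*_{\Phi_v}(b)=\iint\Phi_v(x+ty)\chi(y)\psi_v(f_b(x+ty))\,dy\,dx.$$
The phase is $f_b(x)+t\,df_b(x)y$ plus a polynomial in $y$ with bounded coefficients. Up to a factor of modulus one, the inner integral is therefore the Fourier transform at $t\,df_b(x)$ of a function in a bounded family of test functions. Hence
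$$|F^*_{\Phi_v}(b)|\ll R^{es/2}\int_{|x|\ll1}|df_b(x)|^{-es}dx.$$
Since $s<\ell(f)$, the integral of this over $|b|\asymp R$ is $O(R^{e(N-s/2)})$. Summing over shells proves the claim.

At an archimedean place, the bound involves only finitely many derivatives of $\Phi_v$. A dyadic decomposition and homogeneity then show that $\Phi_v\mapsto F^*_{\Phi_v}$ is continuous from the Schwartz space to $L^1$. Taking projective tensor products gives the same statement over $k\otimes\mathbb R$.

### 4.2. Step 2: Uniformity at Almost All Places

Let $v$ be a place of good reduction, with $q$ odd. For primitive $b\in\mathcal O_v^N$, put
$$W_l(b)=\operatorname{vol}\{x\in X(\mathcal O_v):df_b(x)\equiv0\bmod\varpi^l\}.$$
We claim that, for $m\ge2$,
$$|F_v^*(\varpi^{-m}b)|\le\big(W_{\lfloor m/2\rfloor}(b)\,W_{\lceil m/2\rceil}(b)\big)^{1/2}.\tag{4.1}$$
Set $l=\lfloor m/2\rfloor$ and divide $X(\mathcal O_v)$ into classes modulo $\varpi^l$. The average of the integrand on a class vanishes unless $df_b\equiv0\bmod\varpi^l$ there. This proves (4.1) for even $m$.

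For odd $m$, the average on a remaining class is a normalized quadratic Gauss sum over $\mathbb F_q$. Its squared modulus is the proportion of critical points of its phase. This is the proportion of points in the class with $df_b\equiv0\bmod\varpi^{l+1}$. Now (4.1) follows from the Cauchy–Schwarz inequality.

The integral of $|df_b(x)|^{-s}$ over integral $x$ and primitive $b$ is bounded independently of $v$. Indeed, on a log resolution with numerical data $(N_j,\nu_j)$, Denef's formula [Dn] bounds it by a constant times
$$\sum_{\mathcal I}\prod_{j\in\mathcal I}(q^{\nu_j-sN_j}-1)^{-1},$$
and all the exponents $\nu_j-sN_j$ are positive. Hence $\int W_l(b)\,db\ll q^{-sl}$. By (4.1) and Cauchy–Schwarz,
$$\|F_v^*\|_1=1+a_v+O\Big(\sum_{m\ge2}q^{m(N-s/2)}\Big)=1+a_v+O(q^{2N-s}).$$
Since $s>2N+1$, the product of these norms converges.

### 4.3. Step 3: The Sum over Rational Points

We may assume $\Phi=\Phi_\infty\otimes\Phi_{\rm fin}$, with $\Phi_{\rm fin}$ factorizable. The function $F^*_{\Phi_{\rm fin}}$ is integrable by Steps 1 and 2. It is invariant under a compact open subgroup, which meets $k^N$ in a lattice $\Lambda$. Thus
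$$\sum_{b\in k^N/\Lambda}|F^*_{\Phi_{\rm fin}}(b)|<\infty.$$
Each derivative of $F^*_{\Phi_\infty}$ is of the form $F^*_{\Phi'_\infty}$, and so is integrable. By the Sobolev inequality, the sum of $|F^*_{\Phi_\infty}|$ over a translate of $\Lambda$ is bounded independently of the translate. This proves Proposition 4.1. ∎

## 5. Proof of Theorem B

By Theorem A and dominated convergence, it suffices to prove absolute convergence. We may assume $N\ge1$.

### 5.1. Gram Matrices

For rows 1–4 we use Weil's argument, phrased so as to cover all rational forms. Let $L_b\subset X\oplus X^*$ be the graph of the Hessian of the quadratic form $f_b$. Expanding $|F_\Phi^*(b)|^2$ and substituting $(x+h,x)$ for the two variables gives
$$|F^*_\Phi(b)|^2\le\int_{L_b(\mathbb A)}|\Psi|\ll H(L_b)^{-1}.$$
Here $\Psi$ is the Fourier transform in $x$ of $\Phi(x+h)\overline{\Phi(x)}$, and $H$ is the Plücker height.

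The closure $Z$ of $\{L_b\}$ in the Grassmannian is defined over $k$. Geometrically, it is a Grassmannian in row 1, a spinor variety in row 2, and a Lagrangian Grassmannian in rows 3 and 4. As powers of the dual tautological determinant, its Plücker and anticanonical bundles have respective exponents
$$(2n,\ r+r'),\qquad(2n,\ r-1),\qquad(m,\ r+1),$$
where $m$ is the dimension of the quadratic space. In each case, half the first exponent exceeds the second. The anticanonical height zeta function of a flag variety converges for $\operatorname{Re}s>1$ [FMT], so $\sum_bH(L_b)^{-1/2}<\infty$.

### 5.2. At Most Four Invariants

For a form $g$, write $c(g)$ for the log canonical threshold at $0$ of its Jacobian ideal, and $\sigma(g)$ for the codimension of its critical locus. Then $\sigma(g)\ge c(g)$. The following is proved in Appendix A.

**Proposition 5.1.** *Suppose that $(G,X)$ lies in rows 5–16, is not of divergent type, and has $1\le N\le4$.*

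1. *Every non-zero homogeneous $g$ in the span of the $f_j$ satisfies $c(g)>2N+1$. Consequently $\ell(f)>2N+1$.*
2. *Unless $(G,X)=(\mathrm{Sp}_6,\Lambda^3_0V)$, a general such $g$ of top degree satisfies $\sigma(g)\ge2N+3$.*

It remains to bound $a_v$. If $g$ is the leading form of $f_b$ over $\mathbb F_q$, then
$$|S_v(b)|\ll q^{-\sigma(g)/2}.$$
Indeed, for almost all $v$, Bertini's theorem gives a rational subspace of dimension $\sigma(g)$ on which $g$ is non-singular. Deligne's square-root estimate [De, Théorème 8.4] applies on each of its cosets.

Proposition 5.1 gives $\sigma(g)\ge2N+2$ for every $b\ne0$. Outside the $\mathrm{Sp}_6$ case, it gives $\sigma(g)\ge2N+3$ for $b$ off a hypersurface. These bounds spread out to almost all $v$, so
$$a_v\ll q^{N-(2N+3)/2}+q^{(N-1)-(N+1)}\ll q^{-3/2}.$$
In the $\mathrm{Sp}_6$ case $N=1$, and the same bound follows from (1.1) and Lemma 2.2. Proposition 4.1 now applies.

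### 5.3. Five Invariants

The only remaining pair is $(\mathrm{Spin}_{10},\mathbf{16}+2V)$. Lemma A.2 gives $\ell(f)>11$. At almost all $v$ the pair is split, and we can write
$$f_b=\tfrac12\sum\beta_{jl}(x_j,x_l)+\sum\gamma_j(x_j,s^2),$$
where $\beta$ is a symmetric $2\times2$ matrix, say of rank $r$.

The average of $\psi(f_b)$ over $x_1,x_2$ has modulus $q^{-5r}$ if $\gamma\in\operatorname{im}\beta$ or $s^2=0$, and vanishes otherwise. The proportion of spinors with $s^2=0$ is $O(q^{-5})$. Separating the cases $r=2,1,0$, we obtain
$$a_v\ll q^{5-10}+(q^{3-5}+q^{4-10})+q^{2-5}\ll q^{-2}.$$
Proposition 4.1 completes the proof of Theorem B. ∎

# Part 3. The Pairs of Divergent Type

## 6. Proof of Theorem C

### 6.1. Reduction to Finite Fields

**Lemma 6.1.** *If $\sum_va_v=\infty$ and $\int\Phi\ne0$, then $\sum_b|F^*_\Phi(b)|=\infty$.*

*Proof.* Choose a large finite set of places $S$ such that $\Phi=\Phi_S\otimes\bigotimes_{v\notin S}\mathbf 1_{X(\mathcal O_v)}$. Identify $\bigoplus_{v\notin S}(k_v/\mathcal O_v)^N$ with the subgroup $k^N/\mathcal O_S^N$ of the compact group $C=k_S^N/\mathcal O_S^N$.

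Let $\mu_v$ be the measure with mass $|S_v(b)|/\max(1,a_v)$ at $b/\varpi$, for each $b\ne0$. It is symmetric and has mass $\min(1,a_v)$. So $\delta_0+\mu_v$ has non-negative Fourier transform on $C$. The same holds for the convolution $\mu$ of these measures over any finite set of places outside $S$.

The function $F^*_{\Phi_S}$ is continuous and non-zero at $0$. We can therefore choose a non-zero, continuous, compactly supported, positive definite function $h$ with $0\le h\le|F^*_{\Phi_S}|$. Let $\tilde h$ be its periodization on $C$. Then
$$\sum_{b\in k^N}|F^*_\Phi(b)|\ge\int_C\tilde h\,d\mu\gg_h\mu(C)=\prod_v(1+\min(1,a_v)).$$
The middle inequality follows by expanding $\tilde h$ in its Fourier series and retaining the constant term. The product is unbounded as the finite set grows. ∎

We will show that $a_v\gg q^{-1}$ at almost all places which split completely in a suitable finite extension of $k$. These places have positive density, so Theorem C will follow. In particular, we may work with the split models in the table.

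### 6.2. The Symplectic Families

The summand $V$, if present, does not affect $\nu_v$. Let $\Pi$ be the plane of polynomials $P(t)=t^n+\alpha t+\beta$.

Any homogeneous generator of degree $j$ is a non-zero multiple of $e_j$ plus a polynomial in $e_2,\dots,e_{j-2}$. Hence, for any choice of generators, $\Pi$ is a linear subspace and $\alpha,\beta$ are linear coordinates on it.

Suppose $P$ is squarefree, with irreducible factors of degrees $d_j$. Its fiber in $\Lambda_0^2V$ is a single orbit, whose stabilizer has $\prod_j\#\mathrm{SL}_2(\mathbb F_{q^{d_j}})$ points. Writing $r(P)$ for the number of distinct roots of $P$ in $\mathbb F_q$, we find
$$\nu_v(P)=\frac{\prod_{l=1}^n(1-q^{-2l})}{\prod_j(1-q^{-2d_j})}=1+(r(P)-1)q^{-2}+O(q^{-4}).$$
At the remaining $O(q)$ points of $\Pi$, we use Lemma 2.2. Thus
$$\nu_v|_\Pi=1+(r-1)q^{-2}+\eta,\qquad\|\eta\|_2\ll q^{-5/2}.$$
On the other hand,
$$r(\alpha,\beta)=q^{-1}\sum_{t,u\in\mathbb F_q}\psi(ut^n)\,\psi(ut\alpha+u\beta).$$
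The frequencies $(ut,u)$ with $u\ne0$ are distinct, so $\|r\|_*=q-1$. By (1.1),
$$a_v\ge\big\|\nu_v|_\Pi\big\|_*\ge q^{-1}-O(q^{-3/2}).$$

### 6.3. Triality

Here $x,y,z$ are split octonions, $Q$ is the norm, and
$$f_b=b_0\,\mathrm{tr}(xyz)+b_1Q(x)+b_2Q(y)+b_3Q(z).$$
The average of $\psi(cQ)$ is $q^{-4}$ for $c\ne0$. Suppose $b_0b_1\ne0$. Completing the square in $x$ and using $Q(yz)=Q(y)Q(z)$, we get
$$S_v(b)=q^{-4}\cdot q^{-16}\sum_{y,z}\psi\big(b_2Q(y)+(b_3-b_0^2Q(y)/b_1)\,Q(z)\big).$$
The average of the $z$-dependent factor is $1$ if $Q(y)=b_1b_3/b_0^2$, and is $q^{-4}$ otherwise. The first case occurs for a proportion $q^{-1}+O(q^{-4})$ of the $y$, and $\psi(b_2Q(y))$ is constant on them. Hence $|S_v(b)|=q^{-5}+O(q^{-8})$.

There are $q^2(q-1)^2$ such $b$, so $a_v\gg q^{-1}$. We write $\nu_v^{\rm tri}$ for the function $\nu_v$ of this pair.

### 6.4. The Group $\mathrm{Spin}_9$

The generators have degrees $2$ and $3$, so they are unique up to a linear change. Restrict $\nu_v$ to the affine subspace $Q(x_1)=1$, $(x_1,x_2)=0$.

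The possible $x_1$ form one orbit, with $q^8(1+O(q^{-4}))$ points and stabilizer $\mathrm{Spin}_8$. Under this stabilizer, $x_1^\perp=\mathbf 8$ and $\mathbf{16}=\mathbf 8'\oplus\mathbf 8''$. Write $x_2=x$ and $s=(y,z)$. Up to scalars, the other four invariants become
$$Q(x),\qquad Q(y)+Q(z),\qquad Q(y)-Q(z),\qquad\mathrm{tr}(xyz).$$
After a linear change of coordinates, the restriction of $\nu_v$ is therefore a constant $1+o(1)$ times $\nu_v^{\rm tri}$. Thus $a_v\gg q^{-1}$.

### 6.5. The Group $F_4$

The only non-linear freedom is in the quartic generator $\phi$. We have $\phi(\alpha z,\beta z)=p(\alpha,\beta)\,T(z,z)^2$ for a binary quartic $p$. After a finite extension and a linear change of $(x,y)$, we may assume $\phi(0,y)=0$. Then $\phi$ is a non-zero multiple of $T(x^\#,y^\#)$, plus a quadratic form in the Gram entries with no $T(y,y)^2$ term.

Fix $x_0=\operatorname{diag}(t_1,t_2,t_3)$, with distinct entries summing to zero. Restrict $\nu_v$ to the affine subspace on which $x$ has the same invariants as $x_0$ and $T(x,y)=T(x^\#,y)=0$. The possible $x$ form one orbit, with $q^{24}(1+o(1))$ points.

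The vectors $(1,1,1)$, $(t_1,t_2,t_3)$ and $(t_2t_3,t_3t_1,t_1t_2)$ are independent. So, for $x=x_0$, the conditions on $y$ say that its diagonal vanishes. Let $y_1,y_2,y_3$ be its off-diagonal entries. Then $\det y=\mathrm{tr}(y_1y_2y_3)$. By the same independence, $T(y,y)$, $T(x,y^\#)$ and $\phi$ are independent affine-linear functions of the $Q(y_j)$.

After an affine change of coordinates, the restriction of $\nu_v$ is again a constant $1+o(1)$ times $\nu_v^{\rm tri}$. This completes the proof of Theorem C. ∎

# Appendices

In both appendices we work over $\mathbb C$.

## Appendix A. Explicit Threshold Calculations

### A.1. General Facts

We use the following standard properties of log canonical thresholds (see [La, Chapter 9]).

- They are lower semicontinuous in families and do not increase on restriction to smooth subvarieties. They add for sums of ideals in disjoint variables.
- The threshold of $\mathfrak a$ is at least $c$ if the local volume of $\{|\mathfrak a|\le\varepsilon\}$ is $O(\varepsilon^{2c})$. In particular, it is at least the rank of the Jacobian matrix of the generators.
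- For an ideal generated by forms of degree $e$ on $\mathbb C^n$, the threshold at $0$ is the minimum of $n/e$ and the threshold away from $0$.

Let $g$ be the leading form of $f_b$, of degree $e$. The family $t^ef_b(x/t)$ tends to $g$ as $t\to0$. Hence the Jacobian ideal of $f_b$ has threshold at least $c(g)$ everywhere, and its zero set has codimension at least $\sigma(g)$. Restricting to fixed $b$ gives $\ell(f)\ge\min_gc(g)$.

### A.2. Forms Occurring in the Table

**Lemma A.1.**

1. *A Pfaffian of size $2n\ge4$ has $c=6$.*
2. *The cubic norm of $J_a$ has $c=a+2$.*
3. *The Freudenthal quartic of $J_a$ has $c=a+3$.*
4. *For $\mathrm{Spin}_9$ and $\mathrm{Spin}_{10}$, the cubic $(x,s^2)$ has $c\ge10$.*

*Proof.* (1) The case $n=2$ is a quadratic form of rank $6$. For $n>2$, Gaussian elimination reduces the Jacobian ideal away from $0$ to the case $n-1$. Moreover $n(2n-1)/(n-1)\ge6$.

(2) The Jacobian ideal is $(x^\#)$. Its non-zero zeros are the elements of rank one. They have codimension $a+2$, and $y\mapsto x\times y$ has rank $a+2$ at each of them. Moreover $(3a+3)/2\ge a+2$.

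(3) Any non-zero point $(\alpha,x,y,\beta)$ can be moved into the open set $\alpha\ne0$. There, unipotent translations reduce $\Delta$ to its restriction to $y=0$, which is $\alpha^2\beta^2+4\alpha\det x$. The Jacobian ideal is $(\beta,x^\#)$, with threshold $a+3$. Moreover $(6a+8)/3\ge a+3$.

(4) The Jacobian ideal is $(s^2,x\cdot s)$. For $s\ne0$, the kernel of $x\mapsto x\cdot s$ is totally isotropic. So this map has rank at least $5$, as does its transpose, which is proportional to the differential of $s\mapsto s^2$.

On the shell $|s|\asymp R\le1$, the condition $|s^2|\le\varepsilon$ therefore has volume $O(R^{32}(\varepsilon/R^2)^{10})$. For each such $s$, the bounded $x$ with $|x\cdot s|\le\varepsilon$ have volume $O((\varepsilon/R)^{10})$. Summing over dyadic $R$ gives, in the unit ball,
$$\operatorname{vol}\{|s^2|\le\varepsilon\}\ll\varepsilon^{10},\qquad\operatorname{vol}\{|s^2|,|x\cdot s|\le\varepsilon\}\ll\varepsilon^{20}.\tag{A.1}$$
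This proves (4). ∎

### A.3. Proof of Proposition 5.1

For a quadratic form, $c$ and $\sigma$ equal the rank. Every non-zero quadratic $g$ under consideration has rank at least $2N+3$. Together with Lemma A.1, this settles all cases except the following four.

**Row 12.** Restricting $\Delta(s)+\lambda Q(x)^2$ to $x=0$ gives $c\ge7$.

**Row 13.** The Hessian of $\det$ on $J_8$ has rank at least $10$ at every non-zero point. On the traceless hyperplane it therefore has rank at least $8$. So $c\ge\min(8,13)=8$.

**Row 15, two copies.** Every non-zero $g$ restricts to a non-zero multiple of $\det z$ on some subspace $\{(\alpha z,\beta z)\}$. So $c(g)\ge10$. A general $g$ is equivalent to $\det x+\det y$, for which $\sigma=20$.

**Row 16.** The cubics have $c\ge10$. It remains to treat $g=T(x^\#,y^\#)+\lambda T(x,y)^2$. Its $x$-gradient is
$$M_yx=x\times y^\#+2\lambda T(x,y)y.$$
By compactness, the tenth singular value of $x\mapsto x\times z$ is $\gg|z|$. Since $M_y$ is a rank one perturbation of such a map, its ninth singular value is $\gg|y^\#|$. If $\det y\ne0$, then $M_y$ has rank at least $26$. So some $10\times10$ minor $D(y)$ is not identically zero, and for bounded $y$ the tenth singular value is $\gg|D(y)|$. For $0<\delta\le1$, we obtain
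$$\operatorname{vol}\{|x|\le1:|M_yx|\le\varepsilon\}\ll\varepsilon^{18+2\delta}\,|y^\#|^{-18}|D(y)|^{-2\delta}.$$
The ideal $(y^\#)$ has threshold $10$. By Hölder's inequality, the right-hand side is locally integrable in $y$ for small $\delta$. Thus $c(g)>9$.

To prove $\sigma(g)\ge11$, stratify the critical locus by rank.

- Where $\det y\ne0$, or symmetrically $\det x\ne0$, it has codimension at least $26$.
- The set $y^\#=0$, $\det x=0$ has codimension $11$.
- In the remaining case, $\det x=0$ and $y$ lies in the rank two orbit, which has codimension one. Take $y=\operatorname{diag}(1,1,0)$. Then $M_yx=0$ forces $x_{12}=0$ and $x_{11}=x_{22}$, which are nine linear conditions. The condition $\det x=0$ is a tenth.

This completes the proof. ∎

### A.4. The Pair with Five Invariants

**Lemma A.2.** *For $(\mathrm{Spin}_{10},\mathbf{16}+2V)$, we have $\ell(f)>11$.*

*Proof.* The locus in $X\times\mathbb P^4$ where the threshold is minimal is closed and stable under $\mathrm{GL}_2\times\mathbb G_m$. By scaling and Borel's fixed point theorem, it contains a point $(0,[b])$ with $f_b=Q(x_1)$ or $f_b=(x_1,s^2)$. Normalize $Q(x)=\frac12(x,x)$.

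At the first point, restrict to
$$f_b=Q(x_1)+\beta Q(x_2)+\gamma(x_2,s^2),\qquad x_2=\mu w,\qquad s=\tau s_0,$$
where $w$ and $s_0^2$ are independent. The ideal contains $(x_1,\beta\mu,\gamma\tau^2)$, which has threshold $10+1+\frac12$.

At the second point, restrict to
$$f_b=(x_1,s^2)+\beta Q(x_2)+\gamma(x_1,x_2),\qquad x_2=\mu w.$$
Write $x_1=x'+x''w$, with $x'$ in a fixed complement of $w$. The ideal is
$$(x_1\cdot s,\ s^2+\gamma\mu w,\ \gamma x',\ \beta\mu+\gamma x'').$$
Rescaling $\gamma$ degenerates these generators to $(x_1\cdot s,\ s^2,\ \gamma x',\ \beta\mu)$. The last contributes $1$ to the threshold.

If $|\gamma x'|\le\varepsilon$, then $|\gamma|\le\varepsilon^{1/3}$ or $|x'|\le\varepsilon^{2/3}$. By (A.1), the set where the other generators are at most $\varepsilon$ has volume $O(\varepsilon^{20+2/3}+\varepsilon^{10+12})$. The threshold is therefore at least $11+\frac13$. ∎

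## Appendix B. The Principal Subset

For $(\mathrm{Sp}_6,\Lambda^3_0V)$, Proposition 2.1 follows from the orbit classification in [I1]. Each non-zero fiber is one orbit, with stabilizer $\mathrm{SL}_3$. The zero fiber has a dense orbit with stabilizer $\mathrm{SO}_3\ltimes\mathbb G_a^5$, whose complement is the singular locus and has codimension three. We exclude this pair from now on, and write $\Sigma$ for the critical locus of $f$.

### B.1. The Singular Locus of the Nullcone

**Lemma B.1.** *We have $\dim(\Sigma\cap Y_0)\le d-4$.*

*Proof.* We go through the table.

**Rows 1–4.** Stratify $Y_0$ by the coranks of the tuples of vectors. In the linear, symplectic and orthogonal cases, the strata have respective codimensions
$$(j+l)(n-r-r')+j^2+jl+l^2,\qquad j\Big(2n-2r+\frac{3j+1}2\Big),\qquad j\Big(m-2r+\frac{3j-1}2\Big).$$
The critical strata are those with $j,l\ge1$, with $j\ge2$, and with $j\ge1$, respectively. Each has codimension at least four.

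**The pairs of Proposition 5.1.** The set $\Sigma$ is the union of the critical loci of the $f_b$, for $[b]\in\mathbb P^{N-1}$. These have codimension at least $2N+2$, and at least $2N+3$ for general $b$. So $\Sigma$ has codimension at least $N+4$ in $X$.

**Row 6.** The map $f$ is smooth at regular elements of $\Lambda_0^2V$ [KR]. The nilpotent orbits are indexed by partitions of $n$, and have twice the dimension of the corresponding orbits in $\mathfrak{gl}_n$. So the non-regular ones have codimension at least four.

**Row 8.** Here $d=20$, and $x,y,z$ are isotropic. The locus where one of them vanishes has dimension $14$. At any other critical point, $\overline{yz}\in\mathbb Cx$, and cyclically. If one of the three products is non-zero, this gives dimension at most $7+7+1$. If all vanish, it gives at most $7+4+4$.

**Row 9, $r=2$.** Here $d=28$. At a critical point there is a non-zero triple $(\beta,\gamma,a)$ with
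$$\sum_l\beta_{jl}x_l+\gamma_js^2=0\quad(j=1,2),\qquad(\gamma_1x_1+\gamma_2x_2)\cdot s+as=0.$$
If $\beta\ne0$, some combination $w$ of $x_1,x_2$, indexed by $\mathbb P^1$, is a multiple of $s^2$. Count parameters for the combination, for $s$, for $w$ and for the other vector. This gives at most $1+15+1+7$ when $s^2\ne0$, and $1+11+0+8$ when $s^2=0$.

If $\beta=0$ and $s\ne0$, then $\gamma\neq0$ and $s^2=0$. The isotropic vector $w=\sum\gamma_jx_j$ acts nilpotently, so $w\cdot s=0$. This gives at most $1+11+4+8$. The locus $s=0$ has dimension at most $16$. All these numbers are at most $24$.

**Row 10, $r=2$.** Here $d=31$. The preceding nullcone is cut out of this one by three homogeneous equations, and critical points remain critical. So the dimension is at most $24+3$.

**Row 14.** Here $d=44$. The nilpotent orbits in $\mathbf{26}$ have dimensions $24$, $16$ and $0$. Pairs with neither member in the largest orbit contribute at most $32$. It thus suffices to fix $x=e$, a regular nilpotent symmetric complex matrix, and to show that the relevant $y$ have dimension at most $16$.

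Write $y=S+A$, where $S$ is a traceless symmetric complex matrix, and $A$ is antisymmetric with imaginary octonion entries $u_1,u_2,u_3$. Let $\Gamma$ be the Gram matrix of these entries. The symmetric part of $y^\#$ is $S^\#-\Gamma$, and
$$\det y=\det S-\mathrm{tr}(S\Gamma)+\mathrm{tr}(u_1u_2u_3).$$
Pass to a Jordan basis for $e$ in which the bilinear form is antidiagonal. The equations $T(e,y)=T(e^\#,y)=0$ make $S$ upper triangular, with diagonal $(a,-2a,a)$ and two further free entries. Let $w,v,u$ be the coordinates of $(u_j)$ in this basis. The remaining equations of $Y_0$ are $(u,u)=(u,v)=0$ and
$$h_1=3a^2+(v,v)+2(u,w)=0,\qquad h_2=a^3+a(u,w)-a(v,v)+\iota\,(u\times v,w)=0.$$
Here $\iota\ne0$ is a constant, and $\times$ is the cross product of imaginary octonions.

If $u=0$, then $a=(v,v)=0$, which gives dimension $6+7+2$.

If $u\ne0$, the first four equations define a smooth variety on which $dh_1\ne0$. At a critical point, $dh_2=\mu\,dh_1$ on this variety. Since cross multiplication by $u$ has a three-dimensional kernel, the space $R_u=\{z:u\times z\in\mathbb Cu\}$ has dimension at most four. We now count parameters.

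- Differentiating in $w$ gives $v\in R_u$, and determines $\mu$.
- Substituting $h_1=0$ into $h_2=0$ then gives a cubic in $a$ with leading coefficient $-\frac12$. So $(u,v)$ determines $a$ up to finitely many choices.
- Differentiating in $v$ confines $w$ to a coset of $R_u$.

The dimension is at most $6+4+4+2=16$. ∎

### B.2. Proof of Proposition 2.1

The asymptotic cone of $\Sigma\cap Y_i$ lies in $\Sigma\cap Y_0$. By Lemma B.1, every $Y_i$ is therefore a complete intersection whose singular locus has codimension at least four. In particular, $f$ is flat with normal fibers.

We claim that the smooth locus $Y_i^{\rm sm}$ is $2$-connected. This is clear if $N=0$. Otherwise, intersect $Y_i$ with a general affine subspace of codimension $d-3$. The result is a smooth affine complete intersection threefold, whose closure is smooth and transverse to the hyperplane at infinity. It is diffeomorphic to the Milnor fiber of an isolated complete intersection singularity, and so is homotopy equivalent to a bouquet of $3$-spheres [Hm]. By the Lefschetz theorem for smooth quasi-projective varieties [GM, II.1.2], it has the same $\pi_j$ as $Y_i^{\rm sm}$ for $j\le2$. This proves the claim.

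It follows that $Y_i$ is irreducible, that its units are constant, and that $\operatorname{Pic}(Y_i^{\rm sm})$ is finitely generated. By the Kummer sequence, this group is also divisible, so it vanishes. Thus $Y_i$ is factorial.

Since $G$ has no non-trivial characters, a $G$-stable divisor on $Y_i$ would be cut out by an invariant function. But invariant functions on $Y_i$ are constant, so there is no such divisor. By Rosenlicht's theorem, $Y_i$ has a dense orbit $U_i$, and its complement has codimension at least two. This orbit lies in $Y_i^{\rm sm}$, where $f$ is smooth.

Removing a subset of complex codimension at least two from a manifold preserves $\pi_1$ and $\pi_2$. Hence $U_i=G/H$ is $2$-connected. Since $G$ is also $2$-connected, $H$ is connected and simply connected. Its reductive quotient is therefore semisimple and simply connected. ∎
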